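\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Reach}{\operatorname{Reach}}
\newcommand{\opt}{\operatorname{opt}}

\begin{document}

\title{Eliminating Randomness from Cut Covering and\\ Kernelization via Logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Some algorithms substitute random numbers into the symbolic matrix of a
bipartite graph in order to keep exponentially many of its minors nonzero at
once. No deterministic polynomial-time choice of such numbers is known. We give
a general methodology that does without them. It replaces each variable by a
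block of Taylor coefficients of a logarithm, and it yields representative
families of tuples for gammoids in deterministic polynomial time, with no loss
in the size bound. We give two applications. The first computes, for a digraph
with $k$ terminals, a set of $O(k^3)$ vertices that contains a minimum vertex cut
between every two sets of terminals. The second gives deterministic polynomial
kernels for Odd Cycle Transversal, Edge Bipartization, Almost 2-SAT, and Vertex
Cover above Maximum Matching. Both had been obtained by Kratsch and Wahlstr\"om
with randomization, and the best deterministic algorithms known to us took
quasi-polynomial time.
\end{abstract}

\section{Introduction}\label{sec:intro}

A standard way to use a matrix of indeterminates is to replace them by random
integers. By the lemma of DeMillo, Lipton, Schwartz, and Zippel
\cite{DL,Schwartz,Zippel}, a nonzero minor is then likely to stay nonzero. Chen
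and Kao \cite{CK} saved random bits by substituting approximations of irrational
numbers, with the matching polynomial of a graph as their main example. Lewin and
Vadhan \cite{LV} did the same with truncated power series. The aim behind this
work is to let precision take the place of randomness altogether. For a single
bipartite matching polynomial, randomness has now been removed even in parallel:
Chatterjee, Ghosh, Gurjar, Raj, and Thierauf \cite{CGGRT} proved that bipartite
matching is in NC.

There is a more demanding use of the same matrix, for which even a
\emph{sequential} polynomial-time derandomization has been missing. One
substitution must preserve the ranks of exponentially many submatrices, and the
algorithm does not know which of them will matter. This is how one obtains a
linear representation of a transversal matroid, and from it one of a
\emph{gammoid}, the matroid of vertex-disjoint paths in a digraph \cite{Marx}.
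Kratsch and Wahlstr\"om \cite{KW1,KW2} used such representations to cover all
minimum cuts between terminals by few vertices, and to give polynomial kernels
for Odd Cycle Transversal and Almost 2-SAT. They left open whether these results
can be made deterministic. Lokshtanov et al.\ \cite{LMPSZ} and Gurjar et al.\
\cite{GLMPSZ} derandomized the representations, and with them the kernels, in
quasi-polynomial time. To our knowledge no polynomial bound was known.

In \S\ref{sec:method}, we give a methodology that achieves polynomial time. It
replaces the variable of the $j$-th edge by a block of Taylor coefficients of
$-\ln(1-jt)$. Each element of the matroid thereby receives a subspace instead of
a vector. The methodology rests on two properties.
\begin{itemize}
\item For every set of elements, the dimension of the sum of their subspaces is
$d$ times the rank, up to an error that does not depend on the block size $d$.
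So the relative error falls as more coefficients are used, and no random bit is
needed.
\item A small relative error does no harm to representative families of tuples.
Tensor products of the subspaces and a threshold on dimension give the same size
bound as an exact representation by vectors (Theorem~\ref{thm:rep}).
\end{itemize}

We then give two applications. In \S\ref{sec:cuts}, we cover all minimum cuts
between sets of terminals in deterministic polynomial time
(Theorem~\ref{thm:cover}). In \S\ref{sec:kernels}, we obtain deterministic
polynomial kernels for Almost 2-SAT, Odd Cycle Transversal, Edge Bipartization,
and Vertex Cover above Maximum Matching (Theorem~\ref{thm:kernel} and
Corollary~\ref{cor:kernels}).

Several ingredients come from earlier work. Replacing variables by explicit
blocks and tolerating a small loss of rank is the idea of \cite{CGGRT}, which
builds on subspace designs \cite{GK}; see also Kopparty and Saraf \cite{KS}.
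Explicit matrix substitutions for noncommutative polynomials appear in
\cite{OpenAI,BLMSSS}. Our Lemma~\ref{lem:wronskian} is a variant of these
constructions, proved by the Wronskian method of Hermite--Pad\'e approximation
\cite{Mahler,Shidlovskii}. Multilinear algebra was applied to representative
families by Lov\'asz \cite{Lovasz} and Alon \cite{Alon}, and made algorithmic by
Marx \cite{Marx}. The combinatorial reductions in \S\S\ref{sec:cuts} and
\ref{sec:kernels} are those of \cite{KW2}; we prove them again to show that they
need nothing beyond Theorem~\ref{thm:rep}. What is new is that theorem, and the
resulting deterministic algorithms.

The methodology has limits. It does not produce a representation by vectors. It
handles tuples with one element from each of several gammoids, and not arbitrary
subsets of a single gammoid, so it does not cover every randomized kernel in the
literature. It also leaves open whether matching in general graphs is in NC.

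\section{A general methodology for substituting into matching matrices}
\label{sec:method}

We begin with the following notation.
\begin{itemize}
\item $H$ is a bipartite graph with sides $L$ and $R$. It has $n$ vertices and
$m$ edges, and the edges are numbered $1,\ldots,m$.
\item For $X\subseteq L$, $\nu(X)$ is the largest size of a matching between $X$
and $R$. The set $X$ is \emph{matchable} if $\nu(X)=|X|$.
\item $g=(m+1)n$, and $d$ is any positive integer; $d$ plays the role of
precision.
\item $\lambda_j(t)=-\ln(1-jt)=\sum_{i\ge1}j^it^i/i$. If edge $j$ joins $v\in L$
and $u\in R$, we also write $\lambda_{vu}$ for $\lambda_j$.
\item $P_d$ is the space of rational polynomials in $t$ of degree less than $d$.
\item For a power series $f$, $[f]\in\Q^{d+g}$ lists the coefficients of
$t^d,\ldots,t^{2d+g-1}$ in $f$.
\item If $V_v$ are subspaces of a common space, then $V_X=\sum_{v\in X}V_v$.
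\end{itemize}

\begin{algorithm}\label{alg:blocks}
The input is $H$ and $d$.
\begin{enumerate}
\item For each $v\in L$, form the matrix of the linear map
$\Phi_v:P_d\to(\Q^{d+g})^R$ whose $u$-th component sends $p$ to
$[p\lambda_{vu}]$ if $u$ is adjacent to $v$, and to $0$ otherwise.
\item Output these matrices. Let $V_v$ denote the image of $\Phi_v$.
\end{enumerate}
\end{algorithm}

Every nonzero entry is a number $j^i/i$ with $j\le m$ and $1\le i<2d+g$. So the
algorithm takes time polynomial in $n$ and $d$.

\begin{lemma}\label{lem:wronskian}
If $X$ is matchable and $\sum_{v\in X}\Phi_v(p_v)=0$ with $p_v\in P_d$, then
every $p_v$ is zero.
\end{lemma}

\begin{proof}
Suppose not. Subsets of matchable sets are matchable, so we may assume that $X$
is nonempty and every $p_v$ is nonzero. Let $b_1,\ldots,b_\alpha$ be a basis of
the $\Q$-span of the $p_v$. Let $\Gamma$ be the set of neighbors of $X$, and let
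$\beta=|\Gamma|$ and $h=\alpha+\beta$. Then $1\le\alpha\le|X|\le\beta$, so
$h\le2\beta$ and $h\le n$. By hypothesis, for each $u\in\Gamma$ there is
$q_u\in P_d$ such that
\[
 f_u=\sum_{v\in X\text{ adjacent to }u}p_v\lambda_{vu}-q_u
\]
is divisible by $t^{2d+g}$.

The $h$ series $b_1,\ldots,b_\alpha$ and $f_u$ ($u\in\Gamma$) are linearly
independent over $\Q$. Indeed, suppose $\sum_ia_ib_i+\sum_uc_uf_u=0$. Given
$u\in\Gamma$, choose an edge $j$ joining $u$ to some $v\in X$. Continue this
identity analytically along a loop that winds once around $1/j$ and around no
other point $1/j'$. Only $\lambda_j$ changes, and it changes by a nonzero
constant. Hence $c_up_v=0$. So all $c_u$ vanish, and then all $a_i$ do.

Let $W$ be the Wronskian of these series, i.e., the determinant whose row $i$,
for $0\le i<h$, consists of their $i$-th derivatives. Linear independence in
characteristic zero gives $W\ne0$. Each column of an $f_u$ is divisible by
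$t^{2d+g-h+1}$, so $W$ is divisible by $t^{\beta(2d+g-h+1)}$.

We next remove the logarithms from $W$. By Leibniz's rule,
\[
 f_u^{(i)}=\sum_vp_v^{(i)}\lambda_{vu}+r_{u,i},
\]
where $r_{u,i}$ is a linear combination of $q_u^{(i)}$ and functions
$p_v^{(i-l)}/(1-jt)^l$ with $1\le l\le i$. Each column $(p_v^{(i)})_i$ is a linear
combination of the columns of $b_1,\ldots,b_\alpha$. So column operations replace
every $f_u^{(i)}$ by $r_{u,i}$ without changing $W$. Let
$\Delta=\prod_{j=1}^m(1-jt)$. Multiplying row $i$ by $\Delta^i$ turns its entries
into polynomials of degree at most $d+im$. Thus $\Delta^{h(h-1)/2}W$ is a nonzero
polynomial of degree at most $hd+mh(h-1)/2$. Consequently
\[
 \beta(2d+g-h+1)\le hd+\frac{mh(h-1)}2\le2\beta d+\beta m(h-1).
\]
This gives $g\le(m+1)(h-1)$, contrary to the choice of $g$.
\end{proof}

\begin{theorem}\label{thm:transversal}
For every $X\subseteq L$, the subspaces of Algorithm~\ref{alg:blocks} satisfy
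\[
 d\,\nu(X)\le\dim V_X\le(d+g)\,\nu(X).
\]
\end{theorem}

\begin{proof}
For the lower bound, apply Lemma~\ref{lem:wronskian} to a largest matchable
subset of $X$. For the upper bound, K\H{o}nig's theorem gives a set $C$ of
$\nu(X)$ vertices that covers all edges between $X$ and $R$. If $v\in X\setminus
C$, then $V_v$ lies in the components indexed by $C\cap R$. Hence
$\dim V_X\le d|C\cap L|+(d+g)|C\cap R|$.
\end{proof}

We now pass from matchings to paths. We use the following standard notions
\cite{Oxley}.
\begin{itemize}
\item $G$ is a loopless digraph on a set $V$ of $N$ vertices, and $S\subseteq V$
is a set of \emph{sources}. A single vertex counts as a path.
\item For $X\subseteq V$, $\kappa(X)$ is the largest number of vertex-disjoint
paths from $S$ to $X$. By Menger's theorem, it is also the least size of a vertex
set that meets every path from $S$ to $X$.
\item $\kappa$ is the rank function of a matroid of rank $|S|$, the
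\emph{gammoid} of $(G,S)$.
\item $\cl(Y)=\{v:\kappa(Y+v)=\kappa(Y)\}$, where $Y+v$ abbreviates
$Y\cup\{v\}$. Similarly, $Y-v$ abbreviates $Y\setminus\{v\}$. We have
$\kappa(\cl(Y))=\kappa(Y)$.
\end{itemize}

\begin{theorem}\label{thm:gammoid}
There is a positive integer $\eta=N^{O(1)}$, computable from $(G,S)$, with the
following property. For every $d$, one can compute in deterministic time
polynomial in $N$ and $d$ rational matrices whose column spaces $U_v$ $(v\in V)$
satisfy
\begin{equation}\label{eq:approx}
 d\,\kappa(X)\le\dim U_X\le d\,\kappa(X)+\eta\qquad\text{for all }X\subseteq V.
\end{equation}
\end{theorem}

\begin{proof}
We use the bipartite graph of Ingleton and Piff \cite{IP}. Its side $R$ is $V$.
Its side $L$ has a vertex $x_v$ for each $v\in V$, adjacent only to $v$. It also
has a vertex $y_v$ for each $v\notin S$, adjacent to $v$ and to the in-neighbors
of $v$. Let $K$ be the set of all $y_v$, and let $x(X)=\{x_v:v\in X\}$.

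We claim that $K\cup x(X)$ is matchable if and only if $\kappa(X)=|X|$. Given
$|X|$ disjoint paths from $S$ to $X$, shorten each so that only its first vertex
is a source. Match $x_v$ to $v$ for $v\in X$. Match $y_v$ to the predecessor of
$v$ if $v$ is on a path, and to $v$ otherwise. Conversely, given a matching,
start at each $v\in X$ and, while the current vertex $w$ is not a source, move to
the partner of $y_w$. A vertex of $R$ has at most one partner, and the partner of
$v\in X$ is $x_v$. So no vertex is visited twice, in one walk or in two. The
reversed walks are the required paths.

The matchable sets are the independent sets of a matroid, and $K$ is one of them.
Hence $\nu(K\cup x(X))=|K|+\kappa(X)$ for every $X$. Run
Algorithm~\ref{alg:blocks}. By Lemma~\ref{lem:wronskian}, $\dim V_K=d|K|$.
Compute a rational matrix with kernel $V_K$, and let $U_v$ be the image of
$V_{x_v}$ under it. Then $\dim U_X=\dim V_{K\cup x(X)}-d|K|$. Since $\nu\le N$,
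Theorem~\ref{thm:transversal} gives (\ref{eq:approx}) with $\eta=gN$.
\end{proof}

Now fix a positive integer $p$. For $i=1,\ldots,p$, let a gammoid be given by a
digraph with vertex set $V^i$ and $r_i\ge1$ sources, and let $\cl_i$ be its
closure. A tuple $x=(x_1,\ldots,x_p)$ with $x_i\in V^i$ \emph{escapes}
$(Y_1,\ldots,Y_p)$ if $x_i\notin\cl_i(Y_i)$ for every $i$. The next algorithm
shortens a list of tuples while keeping an escaping tuple for every choice of the
sets $Y_i$ that has one.

\begin{algorithm}\label{alg:rep}
The input is the $p$ gammoids and a list of tuples.
\begin{enumerate}
\item Let $\eta$ be the largest of the $p$ numbers from
Theorem~\ref{thm:gammoid}. Set $\rho=r_1\cdots r_p$ and $d=6p\rho\eta$.
\item For each $i$, compute the subspaces $U^i_v$ of Theorem~\ref{thm:gammoid}.
\item For each tuple $x$ in the list, let
$E_x=U^1_{x_1}\otimes\cdots\otimes U^p_{x_p}$. Let $E_{<x}$ be the sum of the
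spaces $E_z$ over all tuples $z$ that precede $x$.
\item Keep $x$ if and only if $\dim(E_{<x}+E_x)-\dim E_{<x}\ge(d-\eta)^p$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:rep}
For fixed $p$, Algorithm~\ref{alg:rep} runs in deterministic polynomial time and
keeps at most $r_1\cdots r_p$ tuples. Whenever some tuple in the list escapes
$(Y_1,\ldots,Y_p)$, the first such tuple is kept.
\end{theorem}

\begin{proof}
Let $x$ be the first tuple that escapes $(Y_1,\ldots,Y_p)$. Let $F_i=\cl_i(Y_i)$,
let $\pi_i$ be the quotient map by $U^i_{F_i}$, and let
$\pi=\pi_1\otimes\cdots\otimes\pi_p$. Each earlier tuple $z$ has $z_i\in F_i$ for
some $i$. Then $\pi_i(U^i_{z_i})=0$, and so $\pi(E_z)=0$. Thus $\pi(E_{<x})=0$. On
the other hand, adding $x_i$ to $F_i$ raises the rank by one, so
(\ref{eq:approx}) gives
\[
 \dim\pi_i(U^i_{x_i})=\dim U^i_{F_i+x_i}-\dim U^i_{F_i}\ge d-\eta.
\]
Therefore $\dim(E_{<x}+E_x)-\dim E_{<x}\ge\dim\pi(E_x)\ge(d-\eta)^p$, and $x$ is
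kept.

All the spaces $E_x$ lie in $U^1_{V^1}\otimes\cdots\otimes U^p_{V^p}$, which has
dimension at most $\prod_i(dr_i+\eta)$. The increments tested in Step~4 add up to
at most this number. With $\theta=\eta/d=1/(6p\rho)$, the number of tuples kept is
therefore at most
\[
 \prod_{i=1}^p\frac{dr_i+\eta}{d-\eta}
 \le\rho\Bigl(\frac{1+\theta}{1-\theta}\Bigr)^p
 \le\rho(1+3\theta)^p\le\rho\,e^{1/(2\rho)}<\rho+1.
\]

For fixed $p$, the number $d$ is polynomial in the input size. Each $E_x$ is the
column space of a Kronecker product of $p$ rational matrices of polynomial size
and bit length. Step~4 consists of rank computations on such matrices.
\end{proof}

\noindent\emph{Remark.} The bound $r_1\cdots r_p$ is the one given by a random
representation, and it cannot be improved. To see this, take digraphs with no
arcs in which every vertex is a source, and list all tuples. Each tuple $x$ is
the only one that escapes $(V^1-x_1,\ldots,V^p-x_p)$.

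\section{Application to covering minimum cuts}\label{sec:cuts}

We are given a graph with a set of \emph{terminals}. We wish to find a small set
of vertices that contains a minimum cut for every way of separating the
terminals. We treat two settings together.
\begin{itemize}
\item In the \emph{directed setting}, $G$ is a digraph and the terminals are the
vertices of two sets $S$ and $T$, which may overlap. A \emph{demand} is a pair
$A\subseteq S$, $B\subseteq T$. A \emph{cut} for it is a vertex set that meets
every path from $A$ to $B$. Let $r$ be the least size of a cut for $(S,T)$.
\item In the \emph{multiway setting}, $G$ is undirected, $S$ is the set of
terminals, and $s\ge2$ is a constant. A \emph{demand} is a list of disjoint sets
$A_1,\ldots,A_s\subseteq S$. A \emph{cut} for it is a vertex set that meets every
path between two different sets $A_i$. Let $r=|S|$. We regard an edge as two
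opposite arcs.
\end{itemize}
Cuts may contain terminals. In both settings every demand has a cut of size at
most $r$, and there are exponentially many demands.

\subsection{Classical ideas}\label{sec:classical}

This subsection follows Kratsch and Wahlstr\"om \cite{KW2}. A nonterminal is
\emph{essential} if it lies in every minimum cut for some demand. To
\emph{bypass} a vertex $u$ is to delete it and add an arc from each of its
in-neighbors to each of its out-neighbors, discarding loops. After any set of the
remaining vertices is deleted, reachability among the rest is the same with or
without the bypass. So if $u$ is a nonterminal, the cuts in the new graph are
exactly the old cuts that avoid $u$. If $u$ is not essential, the minimum cut
size of every demand is unchanged.

Essential vertices can be recognized through a gammoid $M(G,S)$, defined as
follows. For each $w\in S$, add a new vertex $\hat w$ with a single arc to $w$.
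For each nonterminal $u$, add a copy $u'$ that has an arc from every in-neighbor
of $u$ in $G$ and has no outgoing arc. The sources of $M(G,S)$ are the $|S|$
vertices $\hat w$.

\begin{lemma}\label{lem:essential}
Let $A\subseteq S$, and let $\Pi$ be a set of paths in $G$ that start in $A$. Let
$C$ be a smallest vertex set that meets every path in $\Pi$, and let
$Y=C\cup\{\hat w:w\in S\setminus A\}$. For a nonterminal $u$, the following hold
in $M(G,S)$.
\begin{enumerate}
\item If $u\notin C$ and every path from $A$ to $u$ meets $C$, then
$u'\in\cl(Y)$.
\item If $u$ lies in every smallest set that meets all paths in $\Pi$, then
$u'\notin\cl(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a set $X$ of original vertices and copies, let $\kappa_A(X)$ be the largest
number of disjoint paths from $A$ to $X$. The vertices $\hat w$ with
$w\in S\setminus A$ form an independent set, and each is reached only by its
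one-vertex path. Hence their union with $X$ has rank $|S\setminus A|+\kappa_A(X)$.
So $u'\in\cl(Y)$ if and only if $\kappa_A(C+u')=\kappa_A(C)$. A set that meets all
paths from $A$ to $C$ also meets all paths in $\Pi$. By Menger's theorem and the
choice of $C$, we get $\kappa_A(C)=|C|$.

In case 1, a path from $A$ to $u'$ becomes a walk to $u$ when its last vertex is
replaced by $u$. This walk meets $C$, and $u\notin C$, so the path meets $C$. Thus
$\kappa_A(C+u')\le|C|$, as required.

In case 2, suppose that $\kappa_A(C+u')=|C|$. Then some set $D$ of size $|C|$
meets all paths from $A$ to $C+u'$. It has one vertex on each of $|C|$ disjoint
paths from $A$ to $C$, so it consists of vertices of $G$. It is a smallest set
that meets all paths in $\Pi$, so $u\in D$. Since $u\notin A$, a path from $A$ to
$u$ becomes a path to $u'$ when its last vertex is replaced by $u'$. Hence every
path from $A$ to $u$ meets $D-u$. It follows that $D-u$ meets all paths in $\Pi$,
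contrary to the choice of $C$.
\end{proof}

\subsection{A deterministic algorithm}

If $r=0$, the empty set is a cut for every demand, so assume $r\ge1$. Let $M_0$ be
the gammoid with $r$ new sources, each with an arc to every vertex of $G$ and with
no other arcs. On the vertices of $G$ it is the uniform matroid of rank $r$.
\begin{itemize}
\item In the directed setting, we use the gammoids $M_0$, $M(G,S)$, and
$M(G^{\rm rev},T)$, where $G^{\rm rev}$ is $G$ with its arcs reversed. A
nonterminal $u$ has the tuple $(u,u',u')$.
\item In the multiway setting, we use $M_0$ and $s$ copies of $M(G,S)$. A
nonterminal $u$ has the tuple $(u,u',\ldots,u')$.
\end{itemize}

\begin{algorithm}\label{alg:cover}
The input is $G$ with its terminals.
\begin{enumerate}
\item Run Algorithm~\ref{alg:rep} on the tuples of all nonterminals of the current
graph.
\item If some tuple is not kept, bypass its vertex and return to Step~1.
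\item Output the vertex set $Z$ of the current graph.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:cover}
Algorithm~\ref{alg:cover} runs in deterministic polynomial time. The set $Z$
contains all terminals and, for every demand, a minimum cut of the original graph.
In the directed setting, $|Z|\le|S\cup T|+r|S||T|$. In the multiway setting,
$|Z|\le|S|+|S|^{s+1}$.
\end{theorem}

\begin{proof}
Each round but the last removes a vertex, so the time and size bounds follow from
Theorem~\ref{thm:rep}. By \S\ref{sec:classical}, it remains to show that the tuple
of an essential vertex $v$ is always kept. Take a demand for which $v$ lies in
every minimum cut, and let $C$ be one such cut. We give sets that are escaped by
the tuple of $v$ and by no other tuple.

In $M_0$, take $C-v$. It has fewer than $r$ elements, so its closure contains no
further vertex of $G$. This excludes the tuples of the vertices in $C-v$, but not
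that of $v$.

In the directed setting, let the demand be $(A,B)$. Apply
Lemma~\ref{lem:essential} in $G$ to $A$ and the paths from $A$ to $B$, and in
$G^{\rm rev}$ to $B$ and the reversed paths. Take the two resulting sets $Y$. By
part 2 of the lemma, $v'$ lies in neither closure. In $G-C$, a nonterminal
$u\notin C$ either is not reachable from $A$ or does not reach $B$. By part 1,
$u'$ lies in one of the closures.

In the multiway setting, let the demand be $(A_1,\ldots,A_s)$. For the $i$-th copy
of $M(G,S)$, apply the lemma with $A=\bigcup_{j\ne i}A_j$. Every path between two
different sets of the demand has an end in $A$, and we let $\Pi$ consist of these
paths, oriented to start in $A$. Again $v'$ lies in none of the closures. In
$G-C$, the component of a nonterminal $u\notin C$ meets at most one set of the
demand. So for some $i$ it misses $\bigcup_{j\ne i}A_j$, and $u'$ lies in the
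$i$-th closure.

In both settings the tuple of $v$ is the only one that escapes, and
Theorem~\ref{thm:rep} shows that it is kept.
\end{proof}

For a digraph with a set $S=T$ of $k$ terminals, the final graph of
Algorithm~\ref{alg:cover} has at most $k+k^3$ vertices and preserves the minimum
cut size between every two sets of terminals. The size bounds of
Theorem~\ref{thm:cover} match those of the randomized algorithms in \cite{KW2}.

\section{Application to kernelization}\label{sec:kernels}

A \emph{polynomial kernel} for a problem with a parameter $k$ is a polynomial-time
algorithm that turns each instance into an equivalent instance of the same
problem, of size $k^{O(1)}$. We consider the following problems.
\begin{itemize}
\item \emph{Almost 2-SAT.} Can a 2-CNF formula be made satisfiable by deleting at
most $k$ clauses? In the \emph{variable version}, we delete at most $k$ variables
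together with all clauses that contain them.
\item \emph{Odd Cycle Transversal} and \emph{Edge Bipartization.} Can a graph be
made bipartite by deleting at most $k$ vertices, or at most $k$ edges,
respectively?
\item \emph{Vertex Cover above Maximum Matching.} Does a graph have a vertex cover
whose size exceeds that of a maximum matching by at most $k$?
\end{itemize}
All of them are NP-complete when $k$ is part of the input. We give a kernel for
the variable version of Almost 2-SAT and derive the others from it.

\subsection{Previous results}

A \emph{deletion set} of a 2-CNF formula $F$ is a set of variables whose deletion
leaves $F$ satisfiable. Let $\opt(F)$ be the least size of a deletion set. We
write a unit clause $(\ell)$ as $(\ell\vee\ell)$ and discard tautological clauses.
We need two known algorithms. Both are deterministic and allow repeated clauses.

\begin{fact}[Razgon and O'Sullivan \cite{RO}]\label{fact:fpt}
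Almost 2-SAT on inputs of length $n$ can be decided in time $15^kn^{O(1)}$.
\end{fact}

\begin{fact}[Klein, Plotkin, Rao, and Tardos \cite{KPRT}]\label{fact:approx}
Given a 2-CNF formula of length $n$, one can find in polynomial time a set of
clauses whose deletion leaves it satisfiable and whose size is $O(\log^2n)$ times
the minimum.
\end{fact}

\begin{lemma}\label{lem:start}
Given $F$ and $k$, one can in deterministic polynomial time either decide whether
$\opt(F)\le k$ or find a deletion set of size $O(k^3)$.
\end{lemma}

\begin{proof}
Let $F$ have length $n$ and have $n_0$ variables. Form a formula $F^*$ with a
variable $t_\ell$ for each literal $\ell$. It has $n_0+1$ copies of
$(t_\ell\vee t_{\ell'})$ for each clause $(\ell\vee\ell')$ of $F$, and one clause
$(\neg t_x\vee\neg t_{\neg x})$ for each variable $x$. An assignment that violates
at most $n_0$ clauses of $F^*$ violates only clauses of the second kind, and the
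corresponding variables form a deletion set of $F$. Conversely, a deletion set
gives an assignment that violates that many clauses: make both $t_x$ and
$t_{\neg x}$ true for each deleted $x$. The set of all variables is always a
deletion set. So Facts~\ref{fact:fpt} and \ref{fact:approx} carry over to the
variable version.

If $k\le\log n$, Fact~\ref{fact:fpt} decides the instance in polynomial time.
Otherwise, Fact~\ref{fact:approx} either shows that $\opt(F)>k$ or gives a
deletion set of size $O(k\log^2n)=O(k^3)$.
\end{proof}

\subsection{A deterministic kernel}

Let $X$ be a nonempty deletion set of $F$. As in \cite{KW2}, we first turn $F$
into a cut problem. Find a satisfying assignment of what remains after deleting
$X$, and negate variables outside $X$ so that this assignment makes them all
false. For each $x\in X$, introduce variables $x^0$ and $x^1$, and replace the
literal $x$ by $\neg x^0$ and the literal $\neg x$ by $\neg x^1$. Now every clause
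contains a negative literal. We use the following notation.
\begin{itemize}
\item $G$ is the digraph on the variables of the rewritten formula, including all
$x^0$ and $x^1$, with an arc from $u$ to $v$ for each clause $(\neg u\vee v)$.
\item $S=\{x^0,x^1:x\in X\}$ is its set of sources.
\item $\mathcal P$ consists of a pair $(u,v)$ for each clause
$(\neg u\vee\neg v)$, and the pair $(x^0,x^1)$ for each $x\in X$. The two ends of a
pair may coincide.
\item $\Reach(C)$ is the set of vertices reachable from $S\setminus C$ in $G-C$.
\item A vertex set $C$ is a \emph{pair cut} for a set of pairs if none of these
pairs has both ends in $\Reach(C)$.
\end{itemize}

\begin{lemma}\label{lem:paircut}
The least size of a pair cut for $\mathcal P$ is $|X|+\opt(F)$.
\end{lemma}

\begin{proof}
Let $W$ be a deletion set, and let $\sigma$ satisfy the remaining clauses. Let $C$
consist of $W\setminus X$, both copies of each $x\in W\cap X$, and the copy
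$x^{1-\sigma(x)}$ of each $x\in X\setminus W$. Then $|C|=|X|+|W|$. Make the
vertices of $S\setminus C$ true, and give the other vertices outside $C$ their
values under $\sigma$. This satisfies every rewritten clause that avoids $C$. So
all vertices of $\Reach(C)$ are true, and no pair that comes from a clause lies in
$\Reach(C)$. Each pair $(x^0,x^1)$ meets $C$. Thus $C$ is a pair cut.

Conversely, a pair cut $C$ contains at least one copy of each $x\in X$. Let $W$
consist of $C\setminus S$ and those $x\in X$ with both copies in $C$. Then
$|W|=|C|-|X|$. For $x\in X\setminus W$, set $x=i$, where $x^i\notin C$. Make each
other variable outside $W$ true if and only if it lies in $\Reach(C)$. Consider a
clause of $F$ that avoids $W$. If its rewritten form contains $\neg x^i$ with
$x^i\in C$, then the corresponding literal of $x$ is true. Otherwise the rewritten
form avoids $C$, and it is satisfied by making exactly $\Reach(C)$ true. The
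satisfied literal is not of the form $\neg x^i$, since sources outside $C$ are
reachable. So the original clause is satisfied too.
\end{proof}

\begin{algorithm}\label{alg:kernel}
The input is $F$, $k$, and $X$.
\begin{enumerate}
\item Construct $G$, $S$, and $\mathcal P$.
\item Run Algorithm~\ref{alg:rep} on $\mathcal P$ with two copies of the gammoid
of $(G,S)$. Let $\mathcal P'$ be the set of pairs kept, and let $T$ be the set of
their ends.
\item Run Algorithm~\ref{alg:cover} on $(G,S,T)$. Let $G'$ be its final graph.
\item Output the parameter $k'=k+|X|$ and the following formula $F'$ on the
vertices of $G'$. It has a clause $(w)$ for each $w\in S$, a clause
$(\neg u\vee v)$ for each arc $(u,v)$ of $G'$, and a clause $(\neg u\vee\neg v)$ for
each $(u,v)\in\mathcal P'$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:fewpairs}
In $G$, the least size of a pair cut is the same for $\mathcal P'$ as for
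$\mathcal P$.
\end{lemma}

\begin{proof}
Since $\mathcal P'\subseteq\mathcal P$, it suffices to find a smallest pair cut for
$\mathcal P'$ that is also a pair cut for $\mathcal P$. Among the smallest pair
cuts for $\mathcal P'$, choose $C$ with $|\Reach(C)|$ least. If a set $D$ meets all
paths from $S$ to $C$, then $\Reach(D)\subseteq\Reach(C)$, so $D$ is a pair cut for
$\mathcal P'$. Hence $\kappa(C)=|C|$.

We claim that $u\in\cl(C)$ if and only if $u\notin\Reach(C)$. If
$u\notin\Reach(C)$, then $C$ meets all paths from $S$ to $C+u$, so
$\kappa(C+u)=|C|$. If $u\in\cl(C)$, then some $D$ of size $|C|$ meets all paths from
$S$ to $C+u$. The choice of $C$ forces $\Reach(D)=\Reach(C)$, and
$u\notin\Reach(D)$.

Thus a pair has both ends in $\Reach(C)$ if and only if it escapes $(C,C)$. No
pair of $\mathcal P'$ does so. By Theorem~\ref{thm:rep}, no pair of $\mathcal P$
does.
\end{proof}

\begin{theorem}\label{thm:kernel}
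Algorithm~\ref{alg:kernel} runs in deterministic polynomial time. The formula $F'$
has $O(|X|^4)$ variables, and $\opt(F')=|X|+\opt(F)$. Consequently, the variable
version of Almost 2-SAT has a deterministic polynomial kernel with $O(k^{12})$
variables.
\end{theorem}

\begin{proof}
We have $|S|=2|X|$. Theorem~\ref{thm:rep} gives $|T|\le2|S|^2$. Since $S$ is a cut
for $(S,T)$, Theorem~\ref{thm:cover} shows that $G'$ has $O(|S|^4)$ vertices. Both
theorems give polynomial running time.

After a set $C$ of variables is deleted from $F'$, the first two kinds of clauses
force exactly the vertices reachable from $S\setminus C$ in $G'-C$ to be true. So
the deletion sets of $F'$ are the pair cuts for $\mathcal P'$ in $G'$. By
\S\ref{sec:classical}, these are the pair cuts for $\mathcal P'$ in $G$ that use only
vertices of $G'$. One of them is a smallest pair cut in $G$. Indeed, let $C$ be any
smallest one, and let $B=T\setminus\Reach(C)$. Then $C$ is a cut for the demand
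$(S,B)$. Every cut for this demand is a pair cut for $\mathcal P'$, because each
pair has an end in $B$. By Theorem~\ref{thm:cover}, a minimum such cut lies in
$G'$. Lemmas~\ref{lem:paircut} and \ref{lem:fewpairs} now give
$\opt(F')=|X|+\opt(F)$.

For the kernel, first apply Lemma~\ref{lem:start}. If it decides the instance, or
returns a deletion set of size at most $k$, output a fixed instance with the
correct answer. Otherwise run Algorithm~\ref{alg:kernel} with $|X|=O(k^3)$.
\end{proof}

The randomized kernel of \cite{KW2} also has $O(|X|^4)$ variables. Its bound in
terms of $k$ is smaller only because it starts from a better, randomized,
approximation for $X$.

\begin{corollary}\label{cor:kernels}
Almost 2-SAT, Odd Cycle Transversal, Edge Bipartization, and Vertex Cover above
Maximum Matching have deterministic polynomial kernels.
\end{corollary}

\begin{proof}
It suffices to reduce each problem in polynomial time to the variable version of
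Almost 2-SAT without changing $k$. We then apply Theorem~\ref{thm:kernel}. Since
the variable version is in NP and the original problem is NP-complete, the
resulting instance of size $k^{O(1)}$ reduces back to an instance of the original
problem of size $k^{O(1)}$. The following reductions are standard.

For Odd Cycle Transversal, use a variable for each vertex and the clauses
$(u\vee v)$ and $(\neg u\vee\neg v)$ for each edge $uv$. The deletion sets are the
vertex sets whose removal leaves a bipartite graph. The same formula reduces Edge
Bipartization to Almost 2-SAT, because a monochromatic edge violates exactly one
clause.

For Almost 2-SAT, replace each variable by $k+1$ copies, and add clauses stating
that every two copies are equal. Replace each clause $c=(\ell\vee\ell')$ by the
clauses $(\ell_i\vee y_c)$ and $(\neg y_c\vee\ell'_i)$ for $1\le i\le k+1$, where
$y_c$ is new and $\ell_i,\ell'_i$ are the $i$-th copies of $\ell,\ell'$. After at
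most $k$ deletions, every variable has a surviving copy and the surviving copies
agree. So $c$ is enforced unless $y_c$ is deleted, and deleting $y_c$ has the effect
of deleting $c$.

For Vertex Cover above Maximum Matching, compute a maximum matching $M$. Give each
edge of $M$ a variable, and assign its two literals to the two ends of the edge.
Give each unmatched vertex $u$ a variable $x_u$, the literal $x_u$, and the clause
$(\neg x_u)$. For each edge outside $M$, add the disjunction of the literals of its
ends. Read a true literal as putting its vertex in the cover, and a deleted
variable as putting all its vertices in the cover. Then a smallest vertex cover has
size $|M|$ plus the least size of a deletion set.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, \emph{An extremal problem for sets with applications to
graph theory}, J. Combin. Theory Ser. A, 40 (1985).

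\bibitem{BLMSSS} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi,
P.~Shastri, and A.~K. Sinhababu, \emph{Hitting sets from derivations: Waring rank
and noncommutative ABPs}, arXiv:2609.34436, 2026.

\bibitem{CGGRT} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf,
\emph{Bipartite matching is in NC}, preprint, 2026.

\bibitem{CK} Z.-Z. Chen and M.-Y. Kao, \emph{Reducing randomness via irrational
numbers}, SIAM J. Comput., 29 (2000). Preliminary version in STOC 1997.

\bibitem{DL} R.~A. DeMillo and R.~J. Lipton, \emph{A probabilistic remark on
algebraic program testing}, Inform. Process. Lett., 7 (1978).

\bibitem{GLMPSZ} R.~Gurjar, D.~Lokshtanov, P.~Misra, F.~Panolan, S.~Saurabh, and
M.~Zehavi, \emph{Quasipolynomial-time deterministic kernelization and (gammoid)
representation}, in MFCS 2025.

\bibitem{GK} V.~Guruswami and S.~Kopparty, \emph{Explicit subspace designs},
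Combinatorica, 36 (2016).

\bibitem{IP} A.~W. Ingleton and M.~J. Piff, \emph{Gammoids and transversal
matroids}, J. Combin. Theory Ser. B, 15 (1973).

\bibitem{KPRT} P.~N. Klein, S.~A. Plotkin, S.~Rao, and \'E.~Tardos,
\emph{Approximation algorithms for Steiner and directed multicuts}, J. Algorithms,
22 (1997).

\bibitem{KS} S.~Kopparty and S.~Saraf, \emph{On the CGGRT criterion for detecting
bipartite perfect matchings in NC}, arXiv:2607.15554, 2026.

\bibitem{KW1} S.~Kratsch and M.~Wahlstr\"om, \emph{Compression via matroids: a
randomized polynomial kernel for odd cycle transversal}, ACM Trans. Algorithms, 10
(2014).

\bibitem{KW2} S.~Kratsch and M.~Wahlstr\"om, \emph{Representative sets and
irrelevant vertices: new tools for kernelization}, J. ACM, 67 (2020). Preliminary
version in FOCS 2012.

\bibitem{LV} D.~Lewin and S.~Vadhan, \emph{Checking polynomial identities over any
field: towards a derandomization?}, in STOC 1998.

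\bibitem{LMPSZ} D.~Lokshtanov, P.~Misra, F.~Panolan, S.~Saurabh, and M.~Zehavi,
\emph{Quasipolynomial representation of transversal matroids with applications in
parameterized complexity}, in ITCS 2018.

\bibitem{Lovasz} L.~Lov\'asz, \emph{Flats in matroids and geometric graphs}, in
Combinatorial Surveys, Academic Press, 1977.

\bibitem{Mahler} K.~Mahler, \emph{Perfect systems}, Compositio Math., 19 (1968).

\bibitem{Marx} D.~Marx, \emph{A parameterized view on matroid optimization
problems}, Theoret. Comput. Sci., 410 (2009).

\bibitem{OpenAI} OpenAI, \emph{One rational matrix hitting point for
noncommutative formulas}, preprint, 2026.

\bibitem{Oxley} J.~Oxley, \emph{Matroid Theory}, 2nd ed., Oxford University Press,
2011.

\bibitem{RO} I.~Razgon and B.~O'Sullivan, \emph{Almost 2-SAT is fixed-parameter
tractable}, J. Comput. System Sci., 75 (2009).

\bibitem{Schwartz} J.~T. Schwartz, \emph{Fast probabilistic algorithms for
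verification of polynomial identities}, J. ACM, 27 (1980).

\bibitem{Shidlovskii} A.~B. Shidlovskii, \emph{Transcendental Numbers}, de
Gruyter, 1989.

\bibitem{Zippel} R.~Zippel, \emph{Probabilistic algorithms for sparse
polynomials}, in EUROSAM 1979.

\end{thebibliography}

\end{document}
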